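\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,tikz}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Mod}{Mod}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calB}{\mathcal{B}}

\title{The word problem for mapping class groups in\\ quasi-linear time, uniformly in the surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the word problem for braid groups, and for mapping class groups of orientable surfaces, in $O(n\log(n))$ time on a random access machine.
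The implied constant does not depend on the genus, the number of boundary components, or the number of strands.
\end{abstract}

\section{Introduction}

Suppose that $S=S_{g,b}$ is the compact oriented surface with genus $g$ and $b$ boundary components, and that $\chi(S)<0$.
Let $\Mod(S)$ be the group of orientation-preserving homeomorphisms of $S$, up to isotopy.
Boundary components may be rotated and permuted.

Bell and Schleimer~\cite{BS} solve the word problem for $\Mod(S)$ in $O(n\log^3(n))$ time, where $n$ is the length of the word.
Their constants grow polynomially with $|\chi(S)|$.
Since a word of length $n$ can involve on the order of $n$ handles, this does not improve on the quadratic bound when the surface is part of the input.
In the last question of their paper they ask for a subquadratic algorithm whose constants do not depend on $S$.
We give a quasi-linear one.

\begin{theorem}
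\label{Thm:Word}
There is a deterministic algorithm that, given $g$, $b$, and a word of length $n$ in the standard generators of $\Mod(S_{g,b})$, decides in $O(n\log(n))$ time whether the word is trivial.
The implied constant is absolute.
\end{theorem}

The generators are described in Section~\ref{Sec:Generators}.
We work on a random access machine, which is also the model of the uniform quadratic bound that prompted the question.
For braids we obtain the ordering as well.

\begin{theorem}
\label{Thm:Braid}
There is a deterministic algorithm that, given a word of length $n$ in the Artin generators of a braid group $B_r$, decides in $O(n\log(n))$ time whether the braid is trivial, positive, or negative in the Dehornoy order.
The implied constant is absolute.
\end{theorem}

The quadratic algorithms follow the coordinates of a multi-curve through a sequence of flips.
Faster arithmetic alone cannot improve them.
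For example, the braid $(\sigma_1\sigma_2^{-1})^m\sigma_3\sigma_4\cdots\sigma_m$ has length $O(m)$, but produces on the order of $m$ intersection numbers with on the order of $m$ bits each.
We show that one can follow the multi-curve without writing down its coordinates.
The terms below are defined in Section~\ref{Sec:Coordinates}.

\begin{theorem}
\label{Thm:Flip}
Suppose that $\calT$ is an ideal triangulation with at most $N$ edges, and that $\lambda$ is a normal multi-curve with edge weights at most $N$.
After $O(N\log(N))$ preprocessing time we can perform up to $N$ flips, supplied one at a time, in $O(\log(N))$ time each.
At any moment we can report, in $O(\log(N))$ time,
\begin{itemize}
\item the sign ($-$, $0$, or $+$) of the shear of $\lambda$ at any edge, and
\item $\min(c,N)$, where $c$ is the weight of $\lambda$ at any corner.
\end{itemize}
The algorithm is deterministic and the implied constants are absolute.
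\end{theorem}

Here is the idea.
The strands crossing an edge are numbered in an irregular positional system, which we call a \emph{ruler}.
A position has on the order of $N$ digits.
We are free to choose the ruler on each new edge.
We choose it so that every position needed after a flip takes its low digits from one old position and its high digits from another.
Apart from a single carry, only two digits have to be calculated.
Splicing two strings of digits takes logarithmic time.

\subsection{Generators}
\label{Sec:Generators}

A uniform statement requires generating sets that are chosen uniformly.
Fix a model pair of pants with parametrised boundary.
A \emph{decomposed surface} is an oriented surface glued from copies of the model.
The glued circles are its \emph{cuffs}.

A \emph{pattern} is a connected decomposed surface $X$ with an orientation-preserving homeomorphism $h$ of $X$.
We require that $h$ permutes certain \emph{free} boundary components, respecting their parametrisations, and fixes the others pointwise.
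An \emph{occurrence} of the pattern in $S$ identifies the pants of $X$ with distinct pants of $S$.
It must respect the gluings of $X$ and send free components into $\partial S$.
Extending $h$ by the identity gives an element of $\Mod(S)$.

We fix any finite list of patterns, the same for all surfaces.
A \emph{letter} is an occurrence of a pattern from the list.
We prove Theorem~\ref{Thm:Word} for words in these letters, with a constant depending only on the list.

Now arrange the handles and boundary components of $S_{g,b}$ in a row.
The \emph{standard generators} are the twists of Lickorish~\cite{Lickorish}, the half twists exchanging neighbouring boundary components, and at most one further twist where the handles meet the boundary components; see~\cite{LP}.
With a periodic pants decomposition along the row, one finite list of patterns gives all of these generators, and their inverses, for all $g$ and $b$.

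\subsection{History and other work}

Garside theory solves the word problem in $B_r$ in time $O(n^2r\log(r))$~\cite{Epstein}, or $O(n^2r)$ using the presentation of Birman, Ko, and Lee~\cite{BKL}.
Mosher's automatic structure~\cite{Mosher} gives a quadratic algorithm for each fixed surface.
Hamidi-Tehrani~\cite{HT} gives the bound $O(n^2g^2+ng^2\log(g))$ in closed genus $g$.
Dynnikov removed the dependence on the number of strands, obtaining $O(n^2)$ for both the word problem and the Dehornoy order~\cite[Chapter~XII]{DDRW}.
Dylan Thurston~\cite{Thurston} observed that this method applies to all surfaces.
These are the best uniform bounds that we know of.
Algorithms for other problems, with polynomial dependence on the surface, appear in~\cite{Baroni,Lackenby,MSTY}.

The algorithm of~\cite{BS} rests on divide-and-conquer and fast multiplication; ours uses neither.
We do follow~\cite{BS} in testing a mapping class on cuffs, duals, and double duals, and in using standard train tracks to handle closed surfaces.

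Our data structure borrows several ideas.
Nested sets of marks appear in skip lists~\cite{Pugh}.
Parsing strings so that equal substrings are parsed alike, except near their ends, is due to Mehlhorn, Sundar, and Uhrig~\cite{MSU}; see also Je\.z~\cite{Jez}.
Those methods visit every level of the parse in each operation.
Our strings are exponentially long, so that would take quadratic time in all.
We avoid this by giving up on a canonical parse, and asking for agreement only within each triangle.

\section{Background}

We use a random access machine whose words have $O(\log(n+|\chi(S)|))$ bits.
Addition, subtraction, comparison, shifts, and memory access take unit time.
A letter occupies $O(1)$ words.
We assume that the neighbours of a pair of pants can be found in constant time; for the standard decomposition they are given by a formula.

A data structure is \emph{persistent} if its operations leave their arguments intact, so that copying is free~\cite{DSST}.
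We need two such structures.
All integers in them have $O(\log(N))$ bits.

\begin{lemma}
\label{Lem:Sets}
Sets of $O(N)$ integers can be stored persistently so that each of the following takes $O(\log(N))$ time:
applying $p\mapsto\pm p+c$ to all elements, intersecting with an interval, joining two sets that lie in disjoint intervals, counting the elements in an interval, and finding the $k$th element.
\end{lemma}

\begin{proof}
Use balanced search trees with splitting, joining, and path copying.
Each node records the size of its subtree and a map $p\mapsto\pm p+c$ that is still to be applied to that subtree.
\end{proof}

\begin{lemma}
\label{Lem:Arrays}
Arrays of a fixed length $H=O(N)$ can be stored persistently so that, for polynomially many operations, each of the following takes $O(\log(N))$ time:
creating a constant array, reading or changing an entry, replacing a range by the same range of another array, and finding the first or last index in a range at which two arrays differ.
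\end{lemma}

\begin{proof}
Round $H$ up to a power of two and store an array at the leaves of a complete binary tree.
Never create the same subtree twice: before making a node, look up its height and its two children in a dictionary.
Then equal subtrees have equal names.
Each operation visits or creates $O(\log(N))$ nodes, along a bounded number of paths from the root.
The keys of the dictionary have $O(\log(N))$ bits, so we may use them as addresses.
This memory need not be initialised~\cite[Exercise~2.12]{AHU}.
\end{proof}

\section{Triangulations, coordinates, and braids}
\label{Sec:Coordinates}

Suppose that $\calT$ is an ideal triangulation of a punctured oriented surface.
We allow self-folded triangles, and the surface may be disconnected.
A multi-curve $\lambda$ is \emph{normal} if it meets each triangle in arcs that cut off corners.
The \emph{weight} of a corner is the number of arcs cutting it off.
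The \emph{weight} $w(e)$ of an edge is $|\lambda\cap e|$; it is a sum of two corner weights.

Suppose that $a,b,c,d$ are the sides of the quad about $e$, in cyclic order, starting from an endpoint of $e$.
The \emph{shear} of $\lambda$ at $e$ is
\[
\tfrac12\big(w(a)+w(c)-w(b)-w(d)\big).
\]
If $e$ lies in two distinct triangles then we may \emph{flip} it, replacing it by the other diagonal $e'$.
We have
\begin{equation}
\label{Eqn:Flip}
w(e')=\max\big(w(a)+w(c),\,w(b)+w(d)\big)-w(e).
\end{equation}
Since $e'$ crosses no more strands than two adjacent sides, a flip at most doubles the largest weight.

We recall Dynnikov's coordinates from~\cite[Chapter~XII]{DDRW}.
Puncture the sphere at infinity and at real points $p_0<\cdots<p_{r+1}$.
The group $B_r$ permutes $p_1,\ldots,p_r$.
Triangulate using a vertical line between each pair of consecutive punctures, two vertical rays from each of $p_1,\ldots,p_r$, and a horizontal ray from each of $p_0$ and $p_{r+1}$.
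Each Artin generator is realised by four flips and a relabelling of the edges involved.
Let $\lambda$ consist of $r$ nested round curves, the $k$th surrounding $p_0,\ldots,p_k$.
For a braid $\beta$, let $a_k$ be half the difference of the weights of $\beta(\lambda)$ on the two rays from $p_k$.
Dynnikov proves, with the sign conventions of~\cite{DDRW}, that $\beta$ is trivial if and only if all of the $a_k$ vanish, and that $\beta$ is positive if and only if the first non-zero $a_k$ is positive.

\begin{proof}[Proof of Theorem~\ref{Thm:Braid}, given Theorem~\ref{Thm:Flip}]
Sort the indices occurring in the word and renumber them, preserving their order and reducing all gaps larger than two to two.
This changes neither triviality nor positivity.
So we may assume that $r=O(n)$.
Then $\lambda$ has weights $O(n)$, and we apply Theorem~\ref{Thm:Flip} to the $4n$ flips, with $N=O(n)$.

Set $a_0=0$.
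Up to a fixed sign, the shear at the vertical line between $p_{k-1}$ and $p_k$ is $a_k-a_{k-1}$.
The first non-zero such difference equals the first non-zero $a_k$.
So $r$ sign queries finish the algorithm.
\end{proof}

\section{Train tracks and closed surfaces}

Flips need punctures.
To treat a closed surface we add punctures, and we prevent the multi-curve from winding around them.
We show that this costs a bounded number of flips for each letter.

\subsection{Standard tracks}

Suppose that $S$ is a closed decomposed surface.
Thicken each cuff to an annulus.
A \emph{standard track} is obtained by choosing one of four model tracks in each pair of pants, and one of two in each annulus~\cite[Section~2.6]{PH}.
We take all switches to be trivalent.
A standard track crosses each boundary circle of each annulus once.
Its complementary regions are trigons, two for each pair of pants.

The models in a pair of pants are built from six arcs: three joining distinct boundary components, and three loops.
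Place two points in the disc left by the first three arcs, and draw each loop so that it separates these points.
Let $Z\subset S$ be the set of all such points.
Then every trigon of every standard track contains exactly one point of $Z$.

We use the following facts from the theory of Dehn--Thurston coordinates~\cite{PH,FLP}.
\begin{enumerate}
\item Every multi-curve or measured foliation is carried by a recurrent standard track.
On each track, the weights and the coordinates determine one another locally and linearly.
\item Suppose that $X$ is a union of pants together with all annuli adjacent to them.
A system of essential weighted arcs and curves in $X$, which is standard near $\partial X$, can be made standard by an isotopy fixing $\partial X$.
\item Train paths on a standard track lift to uniform quasi-geodesics in the universal cover.
\end{enumerate}
By (1), a multi-curve $\lambda$ in $S$ has a \emph{standard lift} $\lambda^\circ$ to $S-Z$, built from its coordinates.
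Any standard track that carries $\lambda$ in $S$ carries $\lambda^\circ$ in $S-Z$.
Conversely, a multi-curve in $S-Z$ carried by a standard track is the standard lift of its image.

A standard track $\tau$ has a dual ideal triangulation $\calT(\tau)$ of $S-Z$, with an edge for each branch and a triangle for each switch.
One corner of each triangle corresponds to the cusp of the switch.
A normal multi-curve is carried by $\tau$ exactly when all of these \emph{cusp corners} have weight zero.

\subsection{Correcting the lift}

Suppose that $X$ is as in (2), and that $h$ is a homeomorphism supported in $X$ and preserving $Z$.
A \emph{correction} is a homeomorphism supported in $X$, preserving $Z$, which is isotopic to the identity relative to $\partial X$ when $Z$ is forgotten.

\begin{lemma}
\label{Lem:Correct}
Fix $S$, $X$, and $h$.
There is a finite set $\calB$ of corrections such that, for every multi-curve $\lambda$ in $S$, there is $\beta\in\calB$ with $\beta h(\lambda^\circ)=(h\lambda)^\circ$.
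\end{lemma}

\begin{proof}
There are finitely many standard tracks, so fix a recurrent one, $\tau$.
Positive weights $\mu$ on $\tau$ give a measured foliation $\calF=\calF(\tau,\mu)$, by gluing rectangles and collapsing each trigon to a tripod.
Its singularities are three-pronged and are exactly the points of $Z$.
It is transverse to $\partial X$ and to the edges of $\calT(\tau)$.
Call $\mu$ \emph{generic} if no leaf joins two singularities.
Generic weights are dense.

Suppose that $\mu$ is generic.
Then all leaves are dense, so $h\calF$ meets $X$ in finitely many bands of parallel arcs, unless $X=S$.
By (2), or by (1) if $X=S$, an isotopy supported in $X$ takes $h\calF$ to some $\calF(\tau',\mu')$ with $\tau'$ standard.
No Whitehead moves are needed, and $\mu'$ is positive, because no leaf joins two singularities.
The final map $\beta$ of the isotopy takes singularities to singularities.
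So it is a correction.

We claim that, as $\mu$ varies over generic weights, the maps $\phi=\beta h$ lie in finitely many isotopy classes relative to $Z$.
It suffices to bound the number of times that an edge $t$ of $\phi^{-1}\calT(\tau')$ crosses $\calT(\tau)$, after an isotopy in $S-Z$.
Work in the universal cover of $S$, with lifts of $\phi$ and $h$ that agree at infinity.
Below, ``bounded'' means independently of $\mu$.

By (3), any two prongs at a singularity $p$ form a uniform quasi-geodesic.
So $p$ is at bounded distance from the centre of the ideal triangle spanned by its prongs.
The same holds for $\phi(p)$, and for $h(p)$, as $h$ is a quasi-isometry.
These two points determine the same ideal triangle, so they are at bounded distance.
Thus the endpoints of $t$ are joined by an edge path $\gamma$, in the lift of $\calT(\tau)$, of bounded length.

The arc $t$ and the edges of $\gamma$ are transverse to $\calF$.
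So each embeds in the leaf space, which is a tree, and the image of $\gamma$ covers that of $t$.
Cut $t$ into boundedly many subarcs, so that the leaves through each subarc all meet a single edge of $\gamma$.
Slide each subarc along the leaves to that edge.
By the Euler--Poincar\'e formula the region swept out has no singularities in its interior.
So $t$ is homotopic, in the complement of the singularities, to a path made of boundedly many subarcs of $\gamma$ and leaf segments.
This path makes a detour, of less than a full turn, around each singularity that it meets.
Each leaf segment has both ends on $\gamma$, so by (3) it crosses boundedly many edges.
This proves the claim.

Let $\calB$ contain one correction from each class that arises.
For fixed $\beta$ and $\tau'$, the set of non-negative weights on $\tau$ whose image under $\beta h$ is carried by $\tau'$, in $S-Z$, is closed.
Indeed, by~\eqref{Eqn:Flip} it is the zero set of finitely many continuous functions, the weights of the cusp corners.
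Finitely many of these sets cover the generic weights.
So they cover all weights, and in particular those of multi-curves.
\end{proof}

\begin{proposition}
\label{Prop:Closed}
Suppose that $S$ is a closed decomposed surface with $O(n)$ pants, that $\lambda$ is a multi-curve with Dehn--Thurston coordinates of size $O(n)$, and that $f$ is a word of length $n$.
Then we can decide whether $f(\lambda)=\lambda$ in $O(n\log(n))$ time.
The implied constant does not depend on $S$.
\end{proposition}

\begin{proof}[Proof, given Theorem~\ref{Thm:Flip}]
Enlarge the support $X$ of each letter to include the adjacent annuli.
There are still only finitely many types of pairs $(X,h)$, and we may assume that $h$ preserves $Z$.
For each type, build a closed surface $S_X$ by attaching to $X$ a mirror copy of its pants and interior annuli.
Apply Lemma~\ref{Lem:Correct} to $S_X$ to get a finite set $\calB$.
All of this is done once, before $S$ is given.

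We maintain a standard track $\tau$ that carries the current multi-curve $\kappa$.
We store $\kappa^\circ$, on the triangulation $\calT(\tau)$, using Theorem~\ref{Thm:Flip}.

Suppose that the next letter is $(X,h)$.
The triangles dual to the switches in $X$ form a copy of $X$ with one vertex on each boundary component.
Suppose that $\beta\in\calB$ and that $\tau'$ is a standard track agreeing with $\tau$ outside of $X$.
Then $(\beta h)^{-1}\calT(\tau')$ differs from $\calT(\tau)$ only inside this copy.
So the two are joined by flips there~\cite{Hatcher}.
The sequence of flips depends only on $\beta$ and on the local types of $h$, $\tau$, and $\tau'$; we keep a finite table of such sequences.
For each pair $(\beta,\tau')$ in turn, perform the flips and test whether the cusp corners in $X$ have weight zero.
If not, undo the flips.
If so, relabel by $\beta h$ and replace $\tau$ by $\tau'$.
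In this case $\tau'$ carries $\beta h(\kappa^\circ)$, which therefore equals $(h\kappa)^\circ$.

Some pair passes the test.
To see this, note that the outcome depends only on the weights of $\tau$ in $X$.
These extend, by reflection, to a multi-curve in $S_X$.
Applying $h$ does not change its coordinates outside of $X$, so its image is carried by a standard track that is unchanged there.
Now Lemma~\ref{Lem:Correct} provides $\beta$.

Thus each letter costs $O(1)$ flips and queries.
Take $N=O(n)$ larger than the total number of flips, the number of edges, and every weight that $\lambda$ has on a standard track.
At the end, query all corners.
If one has weight at least $N$ then $f(\lambda)\neq\lambda$.
Otherwise we know all of the weights, and we compare Dehn--Thurston coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Word}, given Theorem~\ref{Thm:Flip}]
Let $\Delta$ consist of the cuffs of $S$, a dual curve for each cuff, and the image of each dual under the twist about its cuff.
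A curve is determined by its intersection numbers with $\Delta$; see~\cite[Expos\'es~6 and~11]{FLP} and~\cite[Section~3]{BS}.
So if $f$ fixes each curve of $\Delta$ then it fixes all curves.
This implies that $f$ is trivial, unless $S$ is one of $S_{0,3}$, $S_{0,4}$, $S_{1,1}$, $S_{1,2}$, or $S_{2,0}$~\cite[Section~3.4]{FM}.
In those cases it suffices to check, in addition, that $f$ acts trivially on the set of boundary components and on $H_1(S;\ZZ/3)$.
That takes linear time.

Only $O(n)$ curves of $\Delta$ meet the support of a letter of $f$; the others are fixed.
These curves and supports lie in a union $S'$ of $O(n)$ pants, which we find by sorting.
Cap every boundary component of $S'$ with a once-holed torus.
The letters extend to the resulting closed surface, and again come from a fixed finite list of patterns.
Two essential curves of $S'$ are isotopic in the closed surface if and only if they are isotopic in $S$.

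Each of our curves meets boundedly many others.
So a greedy colouring divides them into $O(1)$ classes of disjoint curves.
Turn each class into a multi-curve by taking $k$ copies of its $k$th member.
Then $f$ fixes this multi-curve if and only if it fixes every member of the class.
The coordinates have size $O(n)$, so we may apply Proposition~\ref{Prop:Closed} to each class.
\end{proof}

It remains to prove Theorem~\ref{Thm:Flip}.

\section{Rulers}
\label{Sec:Rulers}

This section contains no algorithm.
It constructs the positional systems that the algorithm will use.

We may assume that $N\geq10^6$.
We set
\[
D=N^3,\qquad \rho=200ND,\qquad W=100\rho,\qquad L=150\rho,\qquad \epsilon=300N,\qquad E=10^5N.
\]
Note that $NE\leq D/10$, that $L<D^2$, and that $(L+3\rho)/D<E/3$.
\emph{Time} $t\leq N$ means the moment after $t$ flips.
We set $\rho_t=100(t+1)D$, so that $\rho_t\leq\rho$.

\subsection{Lines and legs}

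Add to $\lambda$ an infinite sequence of parallel loops about each puncture, converging to that puncture.
This does not change any shear.
The strands crossing an edge now form a copy of $\ZZ$, which we call a \emph{line}.
The strands cutting off a corner form a copy of $\NN$, ordered towards the puncture, which we call a \emph{leg}.
A \emph{point} of a line is a gap between consecutive strands.

The three legs of a triangle start at its \emph{centre}, and each side is the union of two legs.
So every line contains two centres, one from each adjacent triangle.
The shear is the signed number of strands between them.
Our task is to decide which of the two centres comes first.

\begin{definition}
A \emph{ruler} on a line or leg is a nested sequence $A_0\supset A_1\supset\cdots$ of sets of strands, where $A_0$ contains all strands.
The elements of $A_j$ are its \emph{$j$--marks}.
The \emph{$j$--distance} between two points is the number of $j$--marks between them.
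Given a centre and a direction, the $k$th $j$--mark in that direction has \emph{$j$--position} $k$.
\end{definition}

We give every line, and every leg, its own ruler.
At time $t$ we require the following, for all $j\geq0$.
\begin{enumerate}
\item[(R1)] In each ruler the $(j+1)$--marks are unbounded in every available direction, and consecutive ones are between $D$ and $12D$ steps apart in the sequence of $j$--marks.
\item[(R2)] On a leg, the first $(j+1)$--mark has $j$--position in $[2D-tE,\,4D+tE]$.
\item[(R3)] Suppose that $U$ is the ruler of a leg, and $A$ is the ruler of a side containing that leg.
Then $A$ and $U$ have the same $(j+1)$--marks beyond the $\rho_t$th $j$--mark of $U$.
\end{enumerate}

At time zero, declare the $k$th added loop about a puncture to be a $j$--mark exactly when $(3D)^j$ divides $k$.
The strands of $\lambda$ are only $0$--marks.
Use this rule on all lines and legs.
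Since $\lambda$ has weights at most $N$, the three conditions hold.

\begin{lemma}
\label{Lem:Offset}
Suppose that $A$ and $U$ are as in (R3).
Let $o_0$ be the centre and let $o_{j+1}$ be the point just after the $\rho_t$th $j$--mark of $U$.
Then $A$ and $U$ have the same $j$--marks beyond $o_j$, and each has at most $\epsilon$ $j$--marks between the centre and $o_j$.
\end{lemma}

\begin{proof}
The first statement is (R3).
We prove the second by induction; it is trivial for $j=0$.
If it holds for $j$ then each ruler has at most $\rho+\epsilon$ $j$--marks before $o_{j+1}$.
By (R1) each has at most $(\rho+\epsilon)/D+1\leq\epsilon$ $(j+1)$--marks there.
\end{proof}

So, beyond $o_j$, the $j$--positions in $A$ and in $U$ differ by a constant.
We call this their \emph{$j$--offset}; its size is at most $\epsilon$.

\subsection{Flipping}

Suppose that we flip the edge $PQ$, which lies in the triangles $PQR$ and $PQS$.
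(In this section and the next, $S$ denotes a vertex.)
Let $x$ and $y$ be their respective centres.
Name the ends so that $P,x,y,Q$ occur in this order, allowing $x=y$.
Let $J$ be the set of strands between $x$ and $y$.
The strands in the quad are arranged as in Figure~\ref{Fig:Quad}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick]
\draw (-2.3,-1) node[left]{$P$} -- (-1,0) -- (-2.3,1) node[left]{$R$};
\draw (2.3,1) node[right]{$Q$} -- (1,0) -- (2.3,-1) node[right]{$S$};
\draw (-1,0) -- node[above]{$J$} (1,0);
\fill (-1,0) circle (2pt) node[below right]{$x$};
\fill (1,0) circle (2pt) node[below left]{$y$};
\end{tikzpicture}
\caption{The tree dual to the strands in the quad. The four sides and two diagonals are the six lines joining its ends.}
\label{Fig:Quad}
\end{figure}

We name lines and legs, and their rulers, by their ends.
The old legs are $xP$, $xR$, $xQ$ and $yQ$, $yS$, $yP$.
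After the flip, the triangle $PRS$ has centre $x$ and legs $xP$, $xR$, $xS$.
The triangle $QRS$ has centre $y$ and legs $yQ$, $yS$, $yR$.
So there are three new objects: the line $RS$ and the legs $xS$ and $yR$.
All other rulers are kept as they are.
For this reason it does not matter whether sides of the quad are identified.
Exchanging $P$ with $Q$, $R$ with $S$, and $x$ with $y$ is a symmetry of the situation.

Five old rulers contain $J$: namely $RQ$, $xQ$, $PQ$, $yP$, and $PS$.
By Lemma~\ref{Lem:Offset}, measuring a $j$--distance with one of them instead of another changes it by at most $4\epsilon$.
This is much less than $D$, and we absorb such errors below.
By (R3) and Lemma~\ref{Lem:Offset} we have the following.
\begin{itemize}
\item[$(*)$] Along $xQ$, the rulers $RQ$, $xQ$, $PQ$ have the same $j$--marks and $(j+1)$--marks at $j$--distance more than $\rho_t+D$ from $x$.
Along $yP$, the same holds for $PS$, $yP$, $PQ$ at $j$--distance more than $\rho_t+D$ from $y$.
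\end{itemize}

Let $d_j$ be the $j$--distance from $x$ to $y$ in $PQ$.
The \emph{level} of the flip is the least $i$ with $d_i\leq L$.
Choose a point $z$ between $x$ and $y$, at $i$--distance $\lfloor d_i/2\rfloor$ from $x$ in $PQ$.
If $i\geq1$ then $d_{i-1}>L$.
By (R1) there are then at least $6\rho/D$ $i$--marks between $z$ and each of $x$ and $y$.
Applying (R1) again gives:
\begin{itemize}
\item[$(**)$] For $j<i$, the $j$--distances from $z$ to $x$ and to $y$ are at least $5\rho$.
\end{itemize}

We now define $RS$ and $xS$; the ruler $yR$ is symmetric to $xS$.

\medskip\noindent
\textbf{Low marks.}
For $j\leq i$, the $j$--marks of $RS$ are those of $RQ$ before $z$ and those of $PS$ after $z$.
The $j$--marks of $xS$ are those of $xQ$ before $z$ and those of $PS$ after $z$.

\medskip\noindent
\textbf{Middle marks.}
For the $(i+1)$--marks of $RS$, again take those of $RQ$ before $z$ and those of $PS$ after $z$.
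Let $k\leq24D$ be the number of steps, in $i$--marks, between the two that are adjacent to $z$.
If $k<D$, delete the one after $z$.
Then, if the interval containing $z$ has more than $12D$ steps, add a mark at its middle.
We call this the \emph{repair}.
It takes place within $i$--distance $13D$ of $z$.

For the $(i+1)$--marks of $xS$, take those of $PS$ that lie beyond the $2D$th $i$--mark of $xS$.
The first of these has $i$--position $k\in[2D,14D]$.
Add marks before it to divide $[0,k]$ into intervals with lengths in $[2D,4D]$.

\medskip\noindent
\textbf{High marks.}
For $j\geq i+2$, the $j$--marks of $xS$ are those of $yS$.
The $j$--marks of $RS$ are those of $xR$ together with those of $yS$.

\begin{proposition}
\label{Prop:Rulers}
These are rulers, and conditions (R1), (R2), and (R3) hold at time $t+1$.
\end{proposition}

\begin{proof}
The conditions only weaken with time.
So we need to check (R1) and (R2) for the new rulers, and (R3) for the new pairs.
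By symmetry these pairs are $(PS,xP)$, $(PS,xS)$, $(RS,xR)$, and $(RS,xS)$.

The pair $(PS,xP)$ consists of old rulers.
By (R3) for $(PQ,xP)$, and by $(*)$, they have the same $(j+1)$--marks beyond $j$--distance $\rho_t+2D$ from $x$.
This is less than $\rho_{t+1}$.
For everything else we consider the $(j+1)$--marks, measured by the $j$--marks, in four cases.

\smallskip\noindent
\emph{Case $j<i$.}
By $(*)$ and $(**)$, the five old rulers have the same $j$--marks and $(j+1)$--marks within $j$--distance $3\rho$ of $z$.
So cutting and rejoining at $z$ preserves nesting and (R1).
The leg $xS$ inherits (R2) from $xQ$.
The pair $(RS,xR)$ inherits (R3) from $(RQ,xR)$.
After $z$ the rulers $PS$, $RS$, and $xS$ coincide.
Before $z$, and beyond the $\rho_t$th $j$--mark of $xQ$, each of them coincides with $PQ$.
So (R3) holds.

\smallskip\noindent
\emph{Case $j=i$.}
The $i$--marks of $xS$ and $PS$ coincide beyond the $\epsilon$th one.
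(For $i\geq1$ this follows from the previous case, as in Lemma~\ref{Lem:Offset}.)
So the middle marks of $xS$ are nested in the low marks; for $RS$ this is immediate.
Conditions (R1) and (R2) hold by construction.
The middle marks of $xS$ and $PS$ agree beyond $i$--position $14D$.
On the leg $xR$, those of $RS$ and $RQ$ agree beyond $i$--distance $13D$ from $x$.
This gives (R3) for $(PS,xS)$ and $(RS,xR)$.

For $(RS,xS)$ it suffices to compare $RS$ with $PS$.
If $d_i\leq2\rho_t+60D$ then $z$ is within $i$--distance $\rho_t+31D$ of $x$.
So $RS$ and $PS$ agree beyond $i$--distance $\rho_t+50D$ from $x$.
Suppose instead that $d_i>2\rho_t+60D$.
By $(*)$, the rulers $RQ$ and $PS$ have the same $i$--marks and $(i+1)$--marks from $\rho_t+D$ after $x$ until $25D$ after $z$.
This stretch includes the interval containing $z$, so there is no repair.
Thus $RS$ and $PS$ agree beyond $\rho_t+D$.
In either case (R3) holds, as $\rho_{t+1}=\rho_t+100D$.

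\smallskip\noindent
\emph{Case $j=i+1$.}
Let $m$ be the first $(i+1)$--mark of $yS$ with $i$--position greater than $2\rho$.
From $m$ onwards the rulers $yS$, $PS$, $xS$, and $RS$ have the same $(i+1)$--marks.
Each has fewer than $(L+3\rho)/D<E/3$ of them between $x$ and $m$.
By (R2), all high marks of $yS$ lie beyond $m$.
So they are nested in the new middle marks, and their spacing is unchanged.
Their $(i+1)$--positions from $x$, in $xS$ or in $RS$, differ from their positions in $yS$ by less than $E$.
The same holds in the direction of $R$.

This gives (R2), and (R1) for all intervals except the central interval of $RS$.
Its length is one less than the sum of two positions, each in $[2D-(t+1)E,\,4D+(t+1)E]$.
So its length lies in $[D,12D]$.
The pair $(PS,xS)$ inherits (R3) from $(PS,yS)$, with the threshold increased by at most $E$.
Finally, $RS$ has exactly the same high marks as $xR$ and $xS$ on those legs.

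\smallskip\noindent
\emph{Case $j\geq i+2$.}
Here the $j$--marks and $(j+1)$--marks are both copied from $xR$ and $yS$.
The previous paragraph applies with no change of positions.
\end{proof}

Set $H=N+3$.

\begin{lemma}
\label{Lem:Top}
Every flip has level at most $N$.
No $H$--mark lies between the two centres of a line.
\end{lemma}

\begin{proof}
We have $|J|\leq2^NN<D^N$.
If $i\geq1$ then $J$ contains two $(i-1)$--marks, so $|J|>D^{i-1}$ by (R1).
Thus $i\leq N$.
It follows that $H$--marks are always high marks, copied from older rulers.
By induction they all belong to added loops.
A loop about a puncture turns the same way in every triangle, so it never lies between two centres.
\end{proof}

\section{Fingers}

The rulers are far too large to store.
We store only what can be seen from the centres.

\subsection{Tables and digits}

Set $W_t=W-tE$, so that $W_t\geq W-D$.
Suppose that $A$ is a ruler and that $x$ is a centre on it.
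For each direction from $x$, and each $j<H$, we define the following.
\begin{itemize}
\item The \emph{$j$--table} is the set of $j$--positions of the $(j+1)$--marks in that direction.
At time $t$ we require it to be correct only up to $W_t$, and we ignore larger entries.
\item The \emph{$j$--digit} is the $j$--position of the first $(j+1)$--mark in that direction.
As an exception, if $A$ is on a line and that position is $1$ in the opposite direction, then the $j$--digit is $\infty$.
\end{itemize}
The \emph{finger} $(A,x)$ consists of an array of tables and an array of digits for each direction.
For a leg we simply speak of the finger of the leg.
Tables have $O(N)$ entries and are stored by Lemma~\ref{Lem:Sets}.
The arrays are stored by Lemma~\ref{Lem:Arrays}.
Each triangle has six fingers: one for each side and one for each leg.

Moving a centre across one mark may change many digits, as in passing from $999$ to $1000$.
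The symbol $\infty$ makes the changed digits constant, so that they can be written all at once.
To avoid rewriting the tables we allow them to lag.
Say that two points of a line are \emph{$j$--twins} if there is exactly one $j$--mark between them, and it is a $(j+1)$--mark.
\emph{We permit the $j$--tables of $(A,x)$ to be those of a $j$--twin of $x$.}
The digits must always be correct.

By (R1), the point $x$ is adjacent to at most one $(j+1)$--mark in the sequence of $j$--marks.
Such a mark exists exactly when one of the two $j$--digits is $1$, and this tells us which side it is on.
The stored tables lag exactly when they put it on the other side.
So, whenever we read a pair of tables, we can correct them by a shift in $O(\log(N))$ time.
The corrected tables are valid up to $W_t-1$.

\begin{lemma}
\label{Lem:ComputeOffset}
The $j$--offset between a leg and a side containing it can be computed from their fingers in $O(\log(N))$ time.
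\end{lemma}

\begin{proof}
Let $p$ be the first entry greater than $\rho$ in the $j$--table of the leg.
By (R3) this mark belongs to both rulers.
By Lemma~\ref{Lem:Offset} its position in the side is within $\epsilon$ of $p$.
By (R1) only one entry in the table of the side is that close.
\end{proof}

\begin{lemma}
\label{Lem:Compare}
From the two fingers of a line we can find, in $O(\log(N))$ time, the order of its centres, the least $i$ with $d_i\leq L$, and the value of $d_i$.
\end{lemma}

\begin{proof}
Orient the line from left to right.
If the centres coincide then their digits agree, and $i=d_i=0$.
Suppose instead that $x$ is strictly to the left of $y$.
Let $h$ be the largest index such that an $h$--mark lies between them.
By Lemma~\ref{Lem:Top} we have $h<H$.
For $j>h$ the two centres have the same $j$--digits.
They lie between the same consecutive $(h+1)$--marks, and the first $h$--mark to the right of $x$ is not an $(h+1)$--mark.
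So the leftward $h$--digit of $x$ is finite, and is less than that of $y$.
Thus comparing the leftward digit arrays, by Lemma~\ref{Lem:Arrays}, gives $h$ and the order of the centres.
The $h$--tables give $d_h$, which is less than $12D$.

Suppose that $d_{j+1}=1$.
Then $d_j=1$ if and only if the rightward $j$--digit of $x$ and the leftward $j$--digit of $y$ both equal $1$.
So if $d_h=1$ we can find the least $j$ with $d_j=1$, by comparing these two arrays with a constant array.
In that case we replace $h$ by this $j$.

We now descend from $h$, one index at a time.
Suppose that we know $k=d_{j+1}\geq1$.
Among the $k$ $(j+1)$--marks between the centres, take the last one listed in the $j$--table of $x$.
Say that it is the $a$th from $x$ and has position $p$.
It is the $(k+1-a)$th from $y$.
If it is listed in the $j$--table of $y$, with position $q$, then $d_j=p+q-1$.
If it is not listed then $a<k$, so $p>W-14D$ and $d_j>2W-16D>L$.

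We stop at index zero, or when the distance exceeds $L$.
Since $d_{h-1}\geq2$, condition (R1) gives $d_{h-2}>D$ and $d_{h-3}\geq D^2>L$.
So there are at most three steps.
\end{proof}

\subsection{Updating}

\begin{proposition}
\label{Prop:Update}
Given the fingers of the two triangles before a flip, we can compute the fingers of the two triangles after it in $O(\log(N))$ time.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{Sec:Rulers}.
Lemma~\ref{Lem:Compare} tells us how to name the ends, and gives $i$ and $d_i$.
The fingers $(PR,x)$, $xP$, and $xR$ do not change.
By symmetry it remains to compute $(PS,x)$, $(RS,x)$, and $xS$.
We treat the same four ranges of $j$ as before.

\smallskip\noindent
\emph{Case $j<i$.}
Copy the tables and digits of $(PS,x)$ from $(PQ,x)$, those of $(RS,x)$ from $(RQ,x)$, and those of $xS$ from $xQ$.
To see that this is correct, note that $d_j>L=W+50\rho$.
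So everything visible from $x$ lies at least $49\rho$ before $y$.
By $(*)$ and the definition of the low marks, in each of the three cases the two rulers have the same $j$--marks and $(j+1)$--marks there.

\smallskip\noindent
\emph{Case $j=i$.}
If $i\geq1$ then, by $(**)$, the points $x$ and $z$ lie beyond $o_i$ on the leg $yP$, and the points $y$ and $z$ lie beyond $o_i$ on the leg $xQ$.
If $i=0$ then all rulers have the same $i$--marks.
In either case the $i$--distances from $z$ to $x$ and to $y$, in any of the five old rulers, are obtained from $\lfloor d_i/2\rfloor$ and $\lceil d_i/2\rceil$ by adding offsets.
These we find by Lemma~\ref{Lem:ComputeOffset}.
So we can convert between $i$--positions measured from $x$, from $y$, and from $z$.

The finger $(PS,y)$ lists the $(i+1)$--marks of $PS$ within $W_t-1$ of $y$.
Further from $y$, in the direction of $P$, the ruler $PS$ coincides with $PQ$ by $(*)$.
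The finger $(PQ,x)$ lists the marks there, up to $W_t-1$ from $x$.
Since $d_i\leq L<2W-10D$, there is no gap between the two ranges.
We join them to get the list of all $(i+1)$--marks of $PS$ from $W_t-1$ before $x$ to $W_t-1$ after $y$.
Symmetrically, we get such a list for $RQ$.

Now follow the definition of the middle marks.
Cut and join these lists at $z$, make the repair, and add the boundedly many initial marks of $xS$ and $yR$.
This gives corresponding lists for $RS$, $xS$, and $yR$.
Restrict the lists to get the new $i$--tables.
Offsets reduce the range of validity by less than $E$.
We have used $O(1)$ operations from Lemma~\ref{Lem:Sets}.

\smallskip\noindent
\emph{Case $j=i+1$.}
Using the lists from the previous case, count the $(i+1)$--marks of $PS$ in $J$.
Shifting the $(i+1)$--tables of $(PS,y)$ by this number gives those of $(PS,x)$.

Next let $m$ be the mark from the proof of Proposition~\ref{Prop:Rulers}.
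We find it in the $i$--table of $yS$ and, using the offset, in our lists.
So we know its $(i+1)$--position in each of $yS$, $xS$, and $(RS,x)$.
All high marks in the direction of $S$ lie beyond $m$.
So shifting the $(i+1)$--table of $yS$ gives that of $xS$, and that of $(RS,x)$ in the direction of $S$.
In the same way, shifting the table of $xR$ gives that of $(RS,x)$ in the direction of $R$.
All of these shifts are less than $E-1$.

In both of the last two cases we read the new digits from the new tables.

\smallskip\noindent
\emph{Case $j\geq i+2$.}
Copy the tables and digits of $xS$ from $yS$.
For $(RS,x)$, copy from $xR$ in the direction of $R$ and from $yS$ in the direction of $S$.
These are correct by the definition of the high marks.
By (R2), no digit is $1$ or $\infty$.

For $(PS,x)$, begin by copying from $(PS,y)$.
The set $J$ contains fewer than $D$ $(i+1)$--marks of $PS$.
So it contains at most one $(i+2)$--mark, and the previous case tells us whether it does.
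If it does not, we are done.

Suppose that it contains one, $u$.
Let $h$ be the largest index such that $u$ is an $h$--mark.
As in the proof of Lemma~\ref{Lem:Top}, we have $h<H$.
Thus $h$ is the least $j\geq i+2$ for which the $j$--digit of $(PS,y)$, in the direction of $P$, is not $1$.
We find it by Lemma~\ref{Lem:Arrays}.
\begin{itemize}
\item For $j>h$ the copied data are correct.
\item For $j=h$, shift the tables by one and recompute the digits.
\item For $i+2\leq j<h$ the points $x$ and $y$ are $j$--twins across $u$.
The copied tables are those of $x$ or of $y$, so they are permitted.
The digits are $1$ in the direction of $S$ and $\infty$ in the direction of $P$.
We copy them from constant arrays.
\end{itemize}

Altogether we have made $O(1)$ calls to Lemmas~\ref{Lem:Sets} and~\ref{Lem:Arrays}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Flip}]
At time zero, every table is a translate of one arithmetic progression, with difference $3D$ and $O(N)$ terms.
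For $j\geq1$ the tables and digits do not depend on $j$.
So we build the progression once, and then each finger in $O(\log(N))$ time.
This is the preprocessing.

Each flip is performed by Proposition~\ref{Prop:Update}.
The sign of a shear is given by Lemma~\ref{Lem:Compare}.

For each leg we also store $\min(c,N)$, where $c$ is the number of strands of $\lambda$ on it.
A flip keeps four of the six legs.
The weight of $xS$ is $|J|$ plus that of $yS$, and the weight of $yR$ is $|J|$ plus that of $xR$.
If $i=0$ then $|J|=d_0$ is known.
If $i\geq1$ then $|J|>L>N$.
In either case we can update the stored values.
\end{proof}

This completes the proofs of Theorems~\ref{Thm:Word} and~\ref{Thm:Braid}.

\section{Remarks and questions}

\begin{remark}
The algorithm writes to $O(n\log(n))$ memory cells, but the dictionary of Lemma~\ref{Lem:Arrays} spreads them over a polynomial range of addresses.
We may use a balanced search tree for the dictionary instead.
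Then the addresses are contiguous, and the running times in Theorems~\ref{Thm:Word} and~\ref{Thm:Braid} become $O(n\log^2(n))$.
\end{remark}

\begin{remark}
Theorem~\ref{Thm:Flip} makes no assumption on the triangulation or on the sequence of flips, and its bound for each flip holds in the worst case.
Two properties of surfaces are responsible.
A flip only compares two points on the same line.
Also, the new line is cut from old lines at points where we already hold fingers.
\end{remark}

The bounds of~\cite{BS} hold on a multi-tape Turing machine.
Our algorithm follows pointers at every step.

\begin{question}
Can a multi-tape Turing machine solve the word problem for braid groups in quasi-linear time, uniformly in the number of strands?
\end{question}

\begin{question}
Can a random access machine do so in linear time?
\end{question}

\end{document}
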